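# Poincaré–Hardy stability of spacelike slices and the energy conditions under uniform limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider sequences of smooth Lorentzian metrics, in any dimension $n+1\ge 3$, that converge locally uniformly to a smooth Lorentzian metric. We prove that if they satisfy the dominant energy condition, for instance if they are vacuum, then the limit satisfies the weak energy condition. No derivative bound, gauge condition, or symmetry is assumed. More precisely, for each $w\ge1$, the condition that every observer measure an energy density $\mu\ge0$ and a mean pressure at most $w\mu$ is closed under uniform convergence. This is a Lorentzian counterpart of Gromov's theorem on $C^0$ limits of scalar curvature bounds. For vacuum sequences, it removes all derivative hypotheses from the positivity theorem of Green and Wald. The proof selects spacelike slices on which weighted Poincaré and Hardy inequalities hold modulo local averages, even where the slices are nearly null.

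## 1. Introduction

### 1.1. Main objective

We consider smooth Lorentzian metrics $\mathbf g_j$ converging locally uniformly to a smooth Lorentzian metric $\mathbf g$. The Einstein equations do not pass to such limits, because oscillations of small amplitude can leave behind an effective matter field. This effect is known as *backreaction*, and it raises the following question.

> Can a uniform limit of vacuum spacetimes, or of spacetimes obeying the dominant energy condition, have negative energy density?

Green and Wald [10] ruled this out in a framework where the first derivatives of $\mathbf g_j$ are uniformly bounded. In Riemannian geometry no such bound is needed: Gromov [11] proved that lower bounds on scalar curvature survive uniform limits. To our knowledge, it was open whether a derivative bound is needed in the Lorentzian case. We prove that it is not (Theorem 2.2).

The difficulty is visible in the Hamiltonian constraint. On a spacelike slice with scalar curvature $R$, second fundamental form $k$, and mean curvature $H$, it reads
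$$R=2\mu+2\Lambda+|k|^2-H^2, \tag{1.1}$$
where $\mu$ is the energy density and $\Lambda$ the cosmological constant. On a fixed slice $H$ is uncontrolled, so $\mu\ge0$ says nothing about $R$. One can instead choose slices with bounded mean curvature. But these may become nearly null on small sets, and then Gromov's theorem does not apply to their induced metrics.

Our localization step draws on the work of B. Le Floch and P.G. LeFloch [16] on the linearized Einstein constraints localized by a weight. Their quadratic functionals are only *semi-coercive*: they control fluctuations around averages, and the averages obey a separate equation. The estimates reduce to weighted Poincaré, Korn, and Hardy inequalities, which remain available on arbitrarily small domains.

Our proof has two steps. First, we localize (1.1) on a small ball, where a weighted Poincaré inequality isolates one mode that measures the curvature at the center. Second, we choose the slices so that their stability functional is semi-coercive modulo local averages. The resulting Poincaré and Hardy inequalities replace the missing derivative bounds. No theorem of [16] is invoked.

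### 1.2. Localization framework

Let $B_s\subset\mathbb R^n$ be the open ball of radius $s$ about the origin, and let $\lambda=1-|x|^2$. On $B_1$ we set
$$\phi_0=e^{-1/\lambda},\qquad v=\partial(1/\lambda)=\frac{2x}{\lambda^2},\qquad A=\partial^2(1/\lambda)=\frac{2}{\lambda^2}I+\frac{8}{\lambda^3}\,x\otimes x .$$
The norm $|v|$ and the trace $\operatorname{tr}A$ are always Euclidean. Let $\mathcal H$ be the space of $\phi\in H^1_0(B_1)$ with
$$\|\phi\|_{\mathcal H}^2=\int(|\partial\phi|^2+\lambda^{-4}\phi^2)\,dx<\infty.$$
The space $C_c^\infty(B_1)$ is dense in $\mathcal H$.

**Definition 1.1.** The *localized Hamiltonian functional* of a smooth Riemannian metric $\gamma$ on $\overline B_1$ is
$$\mathcal Q_\gamma[\phi]=\int_{B_1}\Big(|\nabla\phi|_\gamma^2+(|v|^2-\tau_\gamma)\phi^2\Big)dV_\gamma,\qquad \tau_\gamma=\big(\operatorname{tr}A\;\gamma^{ab}A_{ab}\big)^{1/2},\qquad\phi\in\mathcal H .$$
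For the Euclidean metric we denote it by $\mathcal Q_{\rm E}$.

This functional involves no derivative of $\gamma$.

### 1.3. Outline of the main results

- In Section 2 we define the energy bounds and state their stability (Theorem 2.2), together with its consequences (Corollary 2.3).
- In Section 3 we show that $\mathcal Q_\gamma$ detects scalar curvature (Proposition 3.2), and we compute its small-domain limit (Proposition 3.3).
- In Section 4 we construct slices obeying a Poincaré–Hardy inequality (Theorem 4.1). No energy condition is used there.
- In Section 5 we combine these ingredients and pass to the limit.

### 1.4. Implications for general relativity

#### 1.4.1. Limits with derivative bounds

Burnett [5] conjectured that high-frequency limits of vacuum spacetimes solve the massless Einstein–Vlasov system. Green and Wald [10] proved that the effective stress-energy tensor is traceless and satisfies the weak energy condition. They assumed a uniform bound on first derivatives and the existence of certain weak limits. The relevance of their hypotheses to cosmology was disputed in [4].

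Huneau and Luk proved Burnett's conjecture under $U(1)$ symmetry in an elliptic gauge [13], and in generalized wave coordinates [14]. Limits were also analyzed in $T^2$ symmetry [17] and under angular regularity [19]. All these results require at least an $L^2$ bound on the first derivatives of the metrics in a given gauge.

#### 1.4.2. Limits without derivative bounds

The $C^0$ theory of scalar curvature includes Gromov's theorem, its Ricci flow proof by Bamler [1], and recent positive mass and rigidity theorems such as [9, 20]. These results are Riemannian. In Lorentzian signature, the stability of timelike Ricci lower bounds has been studied by optimal transport [7]. Those bounds express the strong energy condition, and do not control the energy density. Theorem 2.2 controls the energy density under uniform convergence alone.

### 1.5. Notation

Spacetime metrics, curvatures, and normals are written in boldface. For a slice with future unit normal $\mathbf n$, we take $H=\operatorname{div}\mathbf n$. Constants $C,c>0$ may change from line to line. Appendix A lists the order in which the parameters are chosen.

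# Part I. The Hamiltonian constraint on a localized slice

## 2. Definitions and main stability statements

### 2.1. Energy bounds

Fix $n\ge2$ and $\Lambda\in\mathbb R$, and set $\mathbf T=\mathbf{Ric}-\frac12\mathbf R\,\mathbf g+\Lambda\mathbf g$. Given a unit timelike vector $\mathbf n$ and an orthonormal basis $e_1,\dots,e_n$ of $\mathbf n^\perp$, the energy density and the mean pressure are
$$\mu=\mathbf T(\mathbf n,\mathbf n),\qquad p=\frac1n\sum_i\mathbf T(e_i,e_i).$$

**Definition 2.1.** A Lorentzian metric satisfies the *energy bound of index $w$* if $\mu\ge0$ and $p\le w\mu$ for every unit timelike vector $\mathbf n$.

The first inequality is the weak energy condition. The dominant energy condition gives $|\mathbf T(e_i,e_i)|\le\mu$, so it implies the bound of index $1$. Since $(n-1)\mathbf{Ric}(\mathbf n,\mathbf n)=(n-2)\mu+np-2\Lambda$, the bound of index $w$ is equivalent to
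$$\mu\ge0,\qquad \mathbf{Ric}(\mathbf n,\mathbf n)+\frac{2\Lambda}{n-1}\le\kappa\mu,\qquad\text{where }\ \kappa=\frac{n-2+nw}{n-1}. \tag{2.1}$$
The range $w\ge1$ corresponds to $\kappa\ge2$.

### 2.2. Main results

**Theorem 2.2 (Stability of the energy bounds under uniform convergence).** *Fix $w\ge1$. Let $\mathbf g_j$ and $\mathbf g$ be smooth Lorentzian metrics on a manifold of dimension $n+1\ge3$, with $\mathbf g_j\to\mathbf g$ uniformly on compact sets. If every $\mathbf g_j$ satisfies the energy bound of index $w$, then so does $\mathbf g$.*

**Corollary 2.3 (Limits under the dominant energy condition).** *Suppose that $\mathbf g_j\to\mathbf g$ as above and that every $\mathbf g_j$ satisfies the dominant energy condition.*

1. *The limit satisfies the weak energy condition.*
2. *If the limit is a perfect fluid, it satisfies the dominant energy condition.*
3. *If $\Lambda=0$ and every $\mathbf g_j$ also satisfies the strong energy condition $\mathbf{Ric}(\mathbf n,\mathbf n)\ge0$, then so does the limit.*

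*Proof.* Apply Theorem 2.2 with $w=1$. This gives item 1. For a perfect fluid in its rest frame, it gives $\mu\ge0$, $\mu+p\ge0$, and $p\le\mu$, which is item 2.

For item 3, consider the product metrics $\mathbf g_j+dy^2$. Every observer has the form $\sqrt a\,\mathbf n\pm\sqrt{a-1}\,\partial_y$ with $a\ge1$. Its energy density is $\mu+(a-1)\mathbf{Ric}(\mathbf n,\mathbf n)$ and its Ricci curvature is $a\,\mathbf{Ric}(\mathbf n,\mathbf n)$. Hence the products satisfy (2.1) with $\kappa=2$. By Theorem 2.2, the limit obeys $\mu+(a-1)\mathbf{Ric}(\mathbf n,\mathbf n)\ge0$, and we let $a\to\infty$. ∎

Item 3 is in the spirit of [7]. It shows that, when $\Lambda=0$, dust or Vlasov spacetimes cannot converge uniformly to an accelerating Friedmann universe, however large their gradients are.

**Remark 2.4 (Scope of the theorem).** Some restriction on $w$ is necessary. Consider the vacuum plane waves
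$$-2\,du\,d\underline u+a_j(u)^2\big(e^{2s_j}dx^2+e^{-2s_j}dy^2\big),\qquad s_j=j^{-1}\sin ju,\qquad a_j''+(s_j')^2a_j=0,$$
with $a_j(0)=1$ and $a_j'(0)=0$. Near $u=0$ they converge to a null dust with $p=\mu/3>0$; compare [5]. So the statement fails for $n=3$ and $w<1/3$.

We do not treat the intermediate values of $w$, or the weak energy condition without any pressure bound. Nor do we prove the full dominant energy condition for a general limit, or the tracelessness predicted by Burnett's conjecture.

## 3. Semi-coercivity of the localized Hamiltonian functional

### 3.1. Weighted Poincaré and Hardy inequalities

**Lemma 3.1 (Coercivity modulo the average).** *For $\phi\in\mathcal H$, set $\langle\phi\rangle=\int\phi\phi_0\,dx\big/\int\phi_0^2\,dx$. Then*
$$\mathcal Q_{\rm E}[\phi]=\int_{B_1}|\partial(\phi/\phi_0)|^2\phi_0^2\,dx\ \ge\ c\,\|\phi-\langle\phi\rangle\phi_0\|_{\mathcal H}^2 .$$

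*Proof.* Since $\operatorname{div}v=\operatorname{tr}A$, an integration by parts gives $\mathcal Q_{\rm E}[\phi]=\int|\partial\phi+v\phi|^2dx$, which is the stated identity.

The weight is $\phi_0^2=e^{-2/\lambda}$, and $\partial^2(2/\lambda)\ge4I$. The Brascamp–Lieb inequality [3] therefore gives the weighted Poincaré inequality
$$\mathcal Q_{\rm E}[\phi]\ge4\|\phi-\langle\phi\rangle\phi_0\|_{L^2}^2.$$
Moreover $|v|^2-\operatorname{tr}A\ge\lambda^{-4}-C$, which gives the Hardy inequality
$$\|\phi\|^2_{\mathcal H}\le \mathcal Q_{\rm E}[\phi]+C\|\phi\|_{L^2}^2.$$
Apply the latter to $\phi-\langle\phi\rangle\phi_0$, on which $\mathcal Q_{\rm E}$ takes the same value as on $\phi$. ∎

### 3.2. Scalar curvature and the lowest mode

The next statement rests on a Dirac operator with a potential, an idea due to Callias [6] and Witten [21]. It belongs to the family of comparison arguments of Llarull [18] and Cecchini–Zeidler [8].

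**Proposition 3.2 (Localized scalar curvature inequality).** *For every smooth metric $\gamma$ on $\overline B_1$, there is a nonzero $\phi\ge0$ in $\mathcal H$ such that*
$$\mathcal Q_\gamma[\phi]+\frac14\int_{B_1}R_\gamma\,\phi^2\,dV_\gamma\le0 .$$

*Proof.* **1.** *The operator.* Let $\mathrm{Cl}$ be the real Clifford algebra with generators satisfying $\sigma_a\sigma_b+\sigma_b\sigma_a=2\delta_{ab}$. We declare the ordered monomials orthonormal and identify $\mathbb R^n$ with the span of the $\sigma_a$. Left and right multiplication by a unit vector are then symmetric isometries. Let $\Psi\mapsto\widehat\Psi$ be the automorphism with $\widehat\sigma_a=-\sigma_a$.

In the orthonormal frame $e_i=\gamma^{-1/2}\partial_i$, the spin connection acts on $\mathrm{Cl}$-valued functions as $e_i$ plus left multiplication by a bivector. It commutes with the hat and with right multiplication by constants. The operator $D=\sum_i\sigma_i\nabla_{e_i}$ is formally skew-adjoint, and $-D^2=\nabla^*\nabla+R_\gamma/4$ by the Lichnerowicz formula [15]. Set
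$$\mathcal B\Psi=D\Psi+\widehat\Psi\,v .$$
The second term is also skew-adjoint and has square $-|v|^2$. Its anticommutator with $D$ is $\Psi\mapsto\sum_i\sigma_i\widehat\Psi\,e_i(v)$. Hence, for $\Psi$ with components in $\mathcal H$,
$$\|\mathcal B\Psi\|_{L^2}^2=\int\Big(|\nabla\Psi|^2+\big(\tfrac14R_\gamma+|v|^2\big)|\Psi|^2-\sum_i\big\langle\sigma_i\widehat\Psi\,e_i(v),\Psi\big\rangle\Big)dV_\gamma. \tag{3.1}$$

Write $A=\sum_ca_c\,\xi_c\otimes\xi_c$, with $a_c>0$ and $(\xi_c)$ a Euclidean orthonormal basis. By the Cauchy–Schwarz inequality, the last sum in (3.1) is at most
$$\sum_ca_c|\xi_c|_\gamma|\Psi|^2\le\tau_\gamma|\Psi|^2.$$
Kato's inequality then gives
$$\|\mathcal B\Psi\|_{L^2}^2\ge\mathcal Q_\gamma\big[|\Psi|\big]+\frac14\int R_\gamma|\Psi|^2dV_\gamma .$$
It suffices to find a nonzero element of $\ker\mathcal B$.

**2.** *Invariance of the index.* Since $\tau_\gamma\le C_\gamma\lambda^{-3}$, identity (3.1) also gives
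$$\|\Psi\|_{\mathcal H}\le C_\gamma\big(\|\mathcal B\Psi\|_{L^2}+\|\Psi\|_{L^2}\big). \tag{3.2}$$
The embedding $\mathcal H\subset L^2$ is compact. So $\mathcal B$ is semi-Fredholm as a map from even-valued functions in $\mathcal H$ to odd-valued functions in $L^2$. It is norm-continuous along the segment joining $\gamma$ to the Euclidean metric. Its index may therefore be computed in the Euclidean case.

**3.** *The Euclidean index.* An element of the cokernel is an odd $L^2$ solution of $\mathcal B\Psi=0$, smooth in $B_1$. Applying (3.2) to $(\lambda-\varepsilon)_+\Psi$ and letting $\varepsilon\to0$ gives $\lambda^{-1}\Psi\in L^2$. Applying it next to $\min\big(1,(\lambda/\varepsilon-1)_+\big)\Psi$ gives $\Psi\in\mathcal H$.

Now let $\Psi\in\mathcal H$ be any solution. Since $\mathcal Q_{\rm E}\ge0$, the inequalities in Step 1 must be equalities. Thus $\xi_c\widehat\Psi\xi_c=\Psi$ for every $c$. The map $\Psi\mapsto\xi_c\widehat\Psi\xi_c$ reverses the sign of exactly those monomials in the basis $(\xi_c)$ that contain $\xi_c$. So $\Psi$ is scalar, and the equation becomes $\partial\Psi+v\Psi=0$. The kernel is spanned by $\phi_0$, the cokernel is trivial, and the index is $1$. ∎

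### 3.3. The small-domain limit

**Proposition 3.3 (Limit of the lowest mode).** *Let $\gamma^{(r)}=I+r^2h+o(r^2)$ and $W^{(r)}=r^2W_0+o(r^2)$ uniformly on $\overline B_1$ as $r\to0$. Here $W_0$ is a constant, $h$ is smooth, and $\partial_a\partial_bh_{ab}-\partial_a\partial_a\operatorname{tr}h$ is a constant $R_0$. Suppose that for each small $r$ some nonzero $\phi_r\in\mathcal H$ satisfies*
$$\mathcal Q_{\gamma^{(r)}}[\phi_r]+\int W^{(r)}\phi_r^2\,dV_{\gamma^{(r)}}\le0 .$$
*Then $W_0\le R_0/4$.*

*Proof.* We have $\mathcal Q_{\gamma^{(r)}}[\phi]=\mathcal Q_{\rm E}[\phi]+r^2\mathcal Q'[\phi]+o(r^2)\|\phi\|_{\mathcal H}^2$, where
$$\mathcal Q'[\phi]=\int\Big(-h_{ab}\partial_a\phi\,\partial_b\phi+\tfrac12h_{ab}A_{ab}\phi^2+\tfrac12\operatorname{tr}h\,\big(|\partial\phi|^2+(|v|^2-\operatorname{tr}A)\phi^2\big)\Big)dx .$$
Normalize $\|\phi_r\|_{\mathcal H}=1$. Then $\mathcal Q_{\rm E}[\phi_r]=O(r^2)$. By Lemma 3.1, a subsequence converges in $\mathcal H$ to a nonzero multiple of $\phi_0$. Dropping the term $\mathcal Q_{\rm E}\ge0$ and dividing by $r^2$, we obtain $\mathcal Q'[\phi_0]+W_0\int\phi_0^2\,dx\le0$.

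The function $N=\phi_0^2$ satisfies $\partial_a\partial_bN=(4v_av_b-2A_{ab})N$. Therefore
$$\mathcal Q'[\phi_0]=-\frac14\int h_{ab}\big(\partial_a\partial_bN-\delta_{ab}\,\partial_c\partial_cN\big)dx=-\frac{R_0}4\int N\,dx .\qquad∎$$

The operator acting on $N$ in the last line is the adjoint of the linearized Hamiltonian constraint.

# Part II. Slices of the approximating spacetimes

## 4. Poincaré–Hardy stability of spacelike slices

### 4.1. Main statement

Throughout this section and Section 5.1, we take $\mathbf g=-dt^2+\gamma_t$ on $[-1,1]\times\overline B_3$, and $\mathbf g_j\to\mathbf g$ uniformly. We assume that $\mathbf g$ is close to the Minkowski metric in $C^3$, within a small constant depending on $n$. Section 5.2 arranges this by rescaling.

The symbols $\nabla$, $\Delta$, $\operatorname{div}$, and $dV$ refer to $\gamma=\gamma_0$. By the Raychaudhuri equation, the functions
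$$H_0(t,x)=\partial_t\log\sqrt{\det\gamma_t},\qquad V_0(x)=-\partial_tH_0(0,x)$$
satisfy $V_0=|k|^2+\mathbf{Ric}(\partial_t,\partial_t)$ on $\{t=0\}$.

Let $\delta>0$ be small and let $\lambda_*\in(0,\delta^4]$. Choose a smooth cutoff $0\le\zeta\le1$ that equals $1$ where $|\lambda|\le\delta^4$, vanishes where $|\lambda|\ge2\delta^4$, and satisfies $|\nabla\zeta|\le C\delta^{-4}$. On $\overline B_2$, set
$$\ell=\delta(\lambda^2+\lambda_*^2)^{3/4},\qquad K=8\ell^{-2},\qquad m=\zeta\ell^{-2},\qquad\beta=\tfrac1{20}\zeta+(1-\delta)(1-\zeta).$$
The length scale $\ell$ varies slowly:
$$\ell+|\nabla\ell|+\ell|\nabla^2\ell|+\ell|\nabla\zeta|\le C\delta. \tag{4.1}$$
In this section, constants depend only on $n$. We write $o(1)$ for a quantity that tends to zero as $j\to\infty$ with $\delta$ fixed, *uniformly in $x$ and in $\lambda_*$*.

Let $\Sigma=\{t=f(x)\}$ be a graph that is spacelike for $\mathbf g_j$, with induced metric $\gamma_\Sigma$. We identify functions on $\Sigma$ with functions of $x$. Its *tilt* $\nu$ and *tilt defect* $b$ are
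$$\nu=-\mathbf g_j(\partial_t,\mathbf n),\qquad b=(1-\nu^{-2})_+\in[0,1).$$
Its *stability functional* is
$$J[\phi]=\int_\Sigma\Big(|\nabla^\Sigma\phi|^2+\big(|k|^2+\mathbf{Ric}_j(\mathbf n,\mathbf n)\big)\phi^2\Big)dV_\Sigma .$$

Suppose that $\sup|f|=o(1)$, and decompose $\mathbf n=\mathbf n^t\partial_t+\mathbf n^x$. The relations $\mathbf g_j(\mathbf n,\mathbf n)=-1$, $\nu\,dV_\Sigma=\sqrt{-\det\mathbf g_j}\,dx$, and $\gamma_\Sigma^{ab}=\mathbf g_j^{ab}+\mathbf n^a\mathbf n^b$ give
$$\begin{gathered}\nu\ge1-o(1),\qquad \mathbf n^t=(1+o(1))\nu,\qquad|\mathbf n^x|^2\le(b+o(1))\nu^2,\\ \nu\,dV_\Sigma=(1+o(1))\,dV,\qquad\gamma_\Sigma^{ab}\le(1+o(1))\nu^2\gamma^{ab}.\end{gathered} \tag{4.2}$$
These estimates hold however large $\nu$ is.

**Theorem 4.1 (Poincaré–Hardy stability).** *Let $\delta$ be small. For all large $j$, there are $\lambda_*\in(0,\delta^4]$ and a smooth $\mathbf g_j$-spacelike graph $\Sigma$ over a neighborhood of $\overline B_1$ with the following properties.*

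1. *One has $|f|\le o(1)\,\ell$ and $|H-H_0(0,\cdot)|\le o(1)\,\ell^{-1}$.*
2. *One has $\nu\le C$ where $0\le\lambda\le\lambda_*$.*
3. *For every $\phi\in H_0^1(B_1)$, extended by zero, there is $U\in H^1_0(B_2)$ such that*
$$J[\phi]\ge\int_{B_2}\Big(\beta|\nabla U|^2+\ell^{-2}(U-\phi)^2+\big(4b\ell^{-2}-m+V_0-C\delta^2-o(1)\ell^{-2}\big)\phi^2\Big)dV. \tag{4.3}$$

The function $U$ is a local average of $\phi$. The first two terms in (4.3) form a Poincaré inequality, whose constant is almost optimal away from $\partial B_1$. The term $4b\ell^{-2}\phi^2$ is a Hardy inequality on the set where $\Sigma$ is tilted.

### 4.2. The variational problem

We maximize the area plus a nonlocal term. As with Gromov's $\mu$-bubbles [12], the added term is designed for its effect on the second variation. Its main part is a Moreau–Yosida regularization of the Dirichlet energy.

For $h\in L^2(B_2)$, let $\mathsf Sh\in H_0^1(B_2)$ solve
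$$-\operatorname{div}(\beta\nabla\mathsf Sh)+K\,\mathsf Sh=Kh.$$
The averaging operator $\mathsf S$ is a positive self-adjoint contraction of $L^2(K\,dV)$. Moreover,
$$\mathcal D[h]:=\int Kh(h-\mathsf Sh)\,dV=\min_{U\in H_0^1(B_2)}\int\big(\beta|\nabla U|^2+K(U-h)^2\big)dV, \tag{4.4}$$
and the minimum is attained at $U=\mathsf Sh$.

**Lemma 4.2 (Estimates for the averages).** *If $|h|\le M\ell$, then $|\mathsf Sh|\le2M\ell$ on $B_2$ and $|\nabla\mathsf Sh|\le CM$ on $B_{7/4}$.*

*Proof.* By (4.1), $\ell\,|\operatorname{div}(\beta\nabla\ell)|\le C\delta$. So $2M\ell$ is a supersolution, and the maximum principle gives the first bound. The second is the interior gradient estimate on balls of radius $\ell$. ∎

Let $\mathcal A_j(f)$ be the $\mathbf g_j$-area of the graph of $f$ over $B_2$. We abbreviate
$$\int_f^{\tilde f}F=\int_{B_2}\int_{f(x)}^{\tilde f(x)}F\,\sqrt{-\det\mathbf g_j}\,dt\,dx .$$
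Set
$$\omega=\sqrt{\frac{\det\gamma}{\det\gamma_t}},\qquad\varpi=\sqrt{\frac{\det\mathbf g_j}{\det\mathbf g}}=1+o(1),\qquad s_f(x)=\int_0^{f(x)}\varpi(t,x)\,dt ,$$
so that $\omega\sqrt{-\det\mathbf g_j}\,dt\,dx=\varpi\,dt\,dV$. Our functional is
$$\mathcal I(f)=\mathcal A_j(f)-\int_0^f\big(H_0-\omega(K-m)t\big)-\frac12\int Ks_f\,\mathsf Ss_f\,dV .$$
We use the true volume form of $\mathbf g_j$ here. This keeps derivatives of $\mathbf g_j$ out of the prescribed mean curvature.

Let $\mathcal K$ be the set of Lipschitz functions on $\overline B_2$ that vanish on $\partial B_2$, satisfy $|f|\le c_*\ell$, and have a weakly spacelike graph for $\mathbf g_j$. The small constant $c_*=c_*(n)$ is fixed below. These functions are $2$-Lipschitz. The area integrand is continuous, and it is concave in $df$ on the convex set of weakly spacelike slopes. Hence $\mathcal K$ is compact and $\mathcal I$ is upper semicontinuous for uniform convergence.

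Let $f$ be a maximizer of $\mathcal I$ on $\mathcal K$, and set
$$u=\mathsf Ss_f,\qquad F(t,x)=H_0-\omega\big((K-m)t-Ku(x)\big).$$
Expanding the last term of $\mathcal I$ gives, for every $\tilde f\in\mathcal K$ and with $z=s_{\tilde f}-s_f$,
$$0\ge\mathcal I(\tilde f)-\mathcal I(f)=\mathcal A_j(\tilde f)-\mathcal A_j(f)-\int_f^{\tilde f}F-\frac12\int Kz\,\mathsf Sz\,dV. \tag{4.5}$$

### 4.3. The height estimate

**Lemma 4.3 (Flatness at every scale).** *One has $M:=\sup|f|/\ell=o(1)$.*

*Proof.* **1.** *A global estimate.* On weakly spacelike slopes, the area integrand of $\mathbf g_j$ differs by $o(1)$ from
$$\sqrt{\det\gamma_t}\,\big(1-|df|^2_{\gamma_t}\big)_+^{1/2}.$$
Also $\int_0^fH_0=\int(\sqrt{\det\gamma_f}-\sqrt{\det\gamma})\,dx+o(1)$. Since $K\ell^2=8$, Lemma 4.2 shows that replacing $\varpi$ by $1$ in the remaining terms of $\mathcal I$ costs $o(1)$. Therefore
$$0\le\mathcal I(f)-\mathcal I(0)\le-\frac{1-C\sup|f|}2\int|\nabla f|^2dV+\frac12\mathcal D[f]+o(1).$$
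Taking $U=f$ in (4.4) gives $\mathcal D[f]\le(1-\delta)\int|\nabla f|^2dV$. If $c_*$ is small, then $C\sup|f|\le\delta/2$. Hence $\int|\nabla f|^2dV=o(1)$, and the Lipschitz bound gives $\sup|f|=o(1)$.

**2.** *A barrier.* Assume $M>0$ and let $x_0$ be a point where it is attained. If $|\lambda(x_0)|\ge\delta^4/2$, then $\ell(x_0)\ge c\delta^7$ and Step 1 suffices. Otherwise, write $\ell_0=\ell(x_0)$ and suppose that $f(x_0)=M\ell_0$. The opposite sign is treated symmetrically.

Let $B=B(x_0,L\ell_0)$, where $L=L(n)$ is large. For small $\delta$, we have $\zeta=1$ and $0.9\le\ell/\ell_0\le1.1$ on the doubled ball. There, $u_0=\mathsf Sf$ satisfies
$$K(f-u_0)=-\tfrac1{20}\Delta u_0 .$$
Lemma 4.2 and the Schauder estimates, with $f$ Lipschitz, give on $B$
$$|u_0|\le2.2M\ell_0,\qquad|\nabla u_0|\le CM,\qquad|\nabla^2u_0|\le C/\ell_0,\qquad|u-u_0|\le o(1)\ell_0 .$$

Define
$$q=\frac{u_0}{20}+M\ell_0\Big(\frac12+\frac{|x-x_0|^2}{L^2\ell_0^2}\Big).$$
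Then $q\ge\frac38M\ell_0$ on $B$, $q>f$ on $\partial B$, and $f(x_0)-q(x_0)\ge\frac38M\ell_0$. Furthermore $|\nabla q|\le CM$, and
$$mq+\frac1{20}\Delta u_0-\operatorname{div}\frac{\nabla q}{\sqrt{1-|\nabla q|^2}}\ \ge\ \frac M{\ell_0}\Big(0.3-\frac C{L^2}-C_LM\Big)\ \ge\ 0. \tag{4.6}$$
For the last inequality, we first fix $L$ and then take $c_*$ small, recalling that $M\le c_*$.

**3.** *Comparison.* Let $\chi=(f-q)_+$ on $B$ and $\chi=0$ elsewhere. Then $\tilde f=f-\chi$ belongs to $\mathcal K$. The Hessian of $\xi\mapsto\sqrt{1-|\xi|^2}$ is at most $-I$. Using also $\sup|f|=o(1)$, we obtain
$$\mathcal A_j(\tilde f)-\mathcal A_j(f)\ge\int_B\Big(\frac12|\nabla\chi|^2+\frac{\nabla q\cdot\nabla\chi}{\sqrt{1-|\nabla q|^2}}\Big)dV-o(1)|B| .$$
Since $\mathsf S$ is a contraction, the last two terms of (4.5) are bounded below, up to $o(1)|B|$, by
$$\int_{\{\chi>0\}}\Big(\int_q^f\big(mt-K(t-u_0)\big)dt-\frac12K\chi^2\Big)dV\ \ge\ \int_B\big(mq-K(f-u_0)\big)\chi\,dV .$$
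Integrating by parts and using (4.5) and (4.6), we find $\int|\nabla\chi|^2dV\le o(1)\ell_0^n$.

On the other hand, $\chi$ is $3$-Lipschitz and $\chi(x_0)\ge\frac38M\ell_0$. The Poincaré inequality on $B$ gives $\int|\nabla\chi|^2dV\ge cM^{n+2}\ell_0^n$. Hence $M=o(1)$. ∎

In particular, $f$ does not touch the obstacles $\pm c_*\ell$. By Lemma 4.2 and (4.1), along the graph over $B_{7/4}$ we have
$$|F-H_0(0,\cdot)|\le\frac{o(1)}\ell,\qquad-\partial_tF=K-m+V_0+o(1)K,\qquad|\nabla F|\le C+o(1)K. \tag{4.7}$$

### 4.4. Regularity of the slices

We use two results of Bartnik [2].

**(B1)** *Regularity of maximizers* ([2, §6]). Let the metric and the function $F$ be smooth. Consider a weakly spacelike graph that locally maximizes $\mathcal A(f)-\int_0^fF$. Then it is smooth and spacelike with mean curvature $F$, except along null geodesics that lie in the graph and have both endpoints on its boundary.

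**(B2)** *Interior gradient estimate* ([2, §3], with time function $t+\frac1{10}-\frac15|x|^2$). Let a smooth metric on $[-1,1]\times\overline B_1$ be $C^0$-close to the Minkowski metric, with $C^3$ norm at most $C_0$, and let $\|F\|_{C^1}\le C_0$. Consider a smooth spacelike graph over $B_1$ with $|f|\le1/100$ and mean curvature $F$. Then its tilt at the origin is at most a constant $C(n,C_0)$.

**Lemma 4.4 (Smoothness and tilt).** *For large $j$, the graph of $f$ over $B_{3/2}$ is smooth and spacelike, with $H=F$. If $\lambda_*$ is small enough, depending on $j$, then $\nu\le C$ where $0\le\lambda\le\lambda_*$.*

*Proof.* **1.** *Reduction to a local problem.* The last term of (4.5) satisfies
$$\frac12\int Kz\,\mathsf Sz\,dV\le\frac{1+o(1)}2\int K(\tilde f-f)^2dV.$$
Hence $f$ is the *unique* maximizer on $\mathcal K$ of $\tilde f\mapsto\mathcal A_j(\tilde f)-\int_0^{\tilde f}\widetilde F$, where
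$$\widetilde F=F+3K\,(t-f(x)).$$
The function $\widetilde F$ is Lipschitz and equals $F$ on the graph.

**2.** *Approximation.* Keep $j$, $\delta$, and $\lambda_*$ fixed. Approximate $\widetilde F$ uniformly by smooth functions $F_i$ that are bounded in $C^1$. By uniqueness, the corresponding maximizers $f_i\in\mathcal K$ converge uniformly to $f$. For large $i$ they avoid the obstacles, so they are local maximizers.

Along a null geodesic, $t$ is monotone and $|dx|\le2|dt|$. A null geodesic in the graph of $f_i$ therefore has horizontal length at most $4\sup|f_i|\le C\delta$. It cannot join $B_{7/4}$ to $\partial B_2$, so (B1) shows that $f_i$ is smooth and spacelike over $B_{7/4}$.

By (B2) on balls of radius $1/8$, the tilts over $B_{13/8}$ are bounded independently of $i$. The mean curvature equations are then uniformly elliptic, and standard quasilinear estimates give interior $C^{2,\alpha}$ bounds. Thus $f$ is spacelike and $C^{2,\alpha}$, with $H=F$. Bootstrapping the equations for $f$ and $u$ gives smoothness.

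**3.** *The tilt near $\partial B_1$.* All previous estimates in terms of $o(1)$ are uniform in $\lambda_*$. We may therefore choose $\lambda_*$ so that $\ell\,\|\mathbf g_j\|_{C^3}\le1$ where $|\lambda|\le\lambda_*$. Rescale by the factor $\ell$ about such a point. The rescaled metric is bounded in $C^3$, and the rescaled $F$ in $C^1$, by a constant depending only on $n$. The rescaled height is $o(1)$ by Lemma 4.3. Now (B2) gives $\nu\le C$. ∎

### 4.5. Proof of Theorem 4.1

Items 1 and 2 follow from Lemmas 4.3 and 4.4 and from (4.7). By density, it suffices to prove item 3 for $\phi\in C_c^\infty(B_1)$.

**1.** *Second variation.* The variation $f+s\phi/\nu$ lies in $\mathcal K$ for small $s$, and its normal speed is $\phi$. The linearization of $H$ in the normal direction is
$$\Delta_\Sigma\phi-\big(|k|^2+\mathbf{Ric}_j(\mathbf n,\mathbf n)\big)\phi.$$
Tangential motion contributes nothing, since $H=F$ on $\Sigma$. In (4.5) we have $z=sh+O(s^2)$ with $h=\varpi\phi/\nu$. Differentiating (4.5) twice and using (4.4), we get
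$$J[\phi]\ge-\int_\Sigma\mathbf n(F)\,\phi^2\,dV_\Sigma+\mathcal D[h]-\int Kh^2\,dV. \tag{4.8}$$

**2.** *The tilt cancels.* The derivative $\mathbf n(F)$ carries a factor $\nu$, while $dV_\Sigma$ carries a factor $\nu^{-1}$. By (4.2) and (4.7),
$$-\mathbf n(F)\,dV_\Sigma\ge\big(K-m+V_0-C\sqrt b-o(1)K\big)\,dV .$$
We also have
$$h^2\le(1-b+o(1))\phi^2,\qquad(h-\phi)^2\le(b+o(1))\phi^2,\qquad C\sqrt b\le\tfrac18Kb+C\delta^2 .$$

**3.** *Conclusion.* Set $U=\mathsf Sh$. Then
$$K(U-h)^2\ge\tfrac14K(U-h)^2\ge\tfrac18K(U-\phi)^2-\tfrac14K(b+o(1))\phi^2 .$$
Insert these bounds into (4.8), using (4.4). The coefficient of $Kb\phi^2$ is at least $1-\frac18-\frac14\ge\frac12$. Since $K=8\ell^{-2}$, we obtain (4.3). ∎

## 5. Proof of the stability of the energy bounds

### 5.1. Passing to the limit on a fixed domain

We keep the setting of Section 4 and now assume that every $\mathbf g_j$ satisfies (2.1), with $\kappa\ge2$. Fix $\theta\in(0,\frac1{2\kappa}]$ and set
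$$c_\theta=\frac\Lambda2+\frac{2\theta\Lambda}{n-1}.$$
Constants may now also depend on $\theta$ and $\Lambda$. From here on, $H_0$ stands for $H_0(0,\cdot)$.

**Proposition 5.1 (The limiting inequality).** *There is a nonzero $\phi\in\mathcal H$ such that*
$$\mathcal Q_\gamma[\phi]+\int_{B_1}\Big(\theta V_0+c_\theta-\frac14H_0^2\Big)\phi^2\,dV\le0 .$$

*Proof.* **1.** *Use of the energy bound.* Let $\Sigma$ be the slice of Theorem 4.1. By (2.1) and (1.1),
$$\theta\big(|k|^2+\mathbf{Ric}_j(\mathbf n,\mathbf n)\big)\le\frac14\big(|k|^2+2\mu\big)-\frac{2\theta\Lambda}{n-1}=\frac14\big(R_\Sigma+H^2\big)-c_\theta. \tag{5.1}$$
Let $\phi_\delta\ge0$ be given by Proposition 3.2 for the metric $\gamma_\Sigma$, normalized by $\int\phi_\delta^2\,dV=1$.

We need the factor $\theta$ on the potential term of $J$, with no loss in the gradient term. To obtain it, we wind $\phi_\delta$ along a logarithmic spiral. Define
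$$\Phi(s)=\sqrt\theta\,s\,e^{ia\log s}\quad(s>0),\qquad\Phi(0)=0,\qquad\text{where }\ \theta(1+a^2)=1 .$$
Then $|\Phi(s)|^2=\theta s^2$ and $|\Phi'|=1$. Put $\psi_\delta=\Phi(\phi_\delta)$, and let $J[\psi_\delta]$ be the sum of $J$ over its real and imaginary parts. Proposition 3.2 and (5.1) give
$$J[\psi_\delta]\le\int_\Sigma\Big(\tau_{\gamma_\Sigma}-|v|^2+\frac14H^2-c_\theta\Big)\phi_\delta^2\,dV_\Sigma .$$

By (4.2), $\tau_{\gamma_\Sigma}\,dV_\Sigma\le(1+o(1))\,\tau_\gamma\,dV$ and $|\nu^{-1}-1|\le b+o(1)$. On $B_1$ we have $\tau_\gamma\le C\lambda^{-3}$ and $\ell^{-2}\le\delta^{-2}\lambda^{-3}$. Together with item 1 of Theorem 4.1, this yields, for large $j$,
$$J[\psi_\delta]\le\int\Big(\tau_\gamma-(1-\delta)\frac{|v|^2}\nu+\frac14H_0^2-c_\theta+Cb+o(1)\lambda^{-3}\Big)\phi_\delta^2\,dV. \tag{5.2}$$

**2.** *Control of the tilted region.* Apply (4.3) to the real and imaginary parts of $\psi_\delta$, and combine the result with (5.2). For small $\delta$ we have $Cb\le\theta b\ell^{-2}$. Choose $j=j(\delta)$ so large that all the error terms are at most $C\delta\lambda^{-3}$. We obtain a complex-valued $U_\delta\in H_0^1(B_2)$ with
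$$\int_{B_2}\Big(\beta|\nabla U_\delta|^2+\ell^{-2}|U_\delta-\psi_\delta|^2\Big)dV+\int_{B_1}\Big(\mathcal Y-\tau_\gamma+\theta V_0+c_\theta-\frac14H_0^2-C\delta\lambda^{-3}\Big)\phi_\delta^2\,dV\le0, \tag{5.3}$$
where
$$\mathcal Y=(1-\delta)\,\nu^{-1}|v|^2+\theta\,(3b\ell^{-2}-m).$$
We claim that, for small $\delta$,
$$\mathcal Y\ge\mathcal Y_\delta:=\min\Big((1-\delta)|v|^2,\ \tfrac\theta2\,\delta^{-2}\lambda^{-3}\Big). \tag{5.4}$$
To see this, note that $\nu^{-1}\ge1-b$ everywhere, and that $3\ell^{-2}\ge\delta^{-2}\lambda^{-3}$ where $\lambda\ge\lambda_*$. There are three regions.

- Where $\lambda\ge2\delta^4$, we have $m=0$. So $\mathcal Y$ is at least a convex combination of $(1-\delta)|v|^2$ and $\theta\delta^{-2}\lambda^{-3}$.
- Where $\lambda_*\le\lambda\le2\delta^4$, we have $(1-\delta)|v|^2\ge\delta^{-4}\lambda^{-3}\ge3\theta\ell^{-2}$. So $\mathcal Y\ge3\theta\ell^{-2}-\theta m\ge2\theta\ell^{-2}$.
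- Where $\lambda\le\lambda_*$, we have $\nu\le C$. So $\mathcal Y\ge c\lambda^{-4}-\delta^{-2}\lambda^{-3}\ge(c\delta^{-4}-\delta^{-2})\lambda^{-3}$.

This proves (5.4). The lower bound $\mathcal Y_\delta$ no longer involves the slice.

**3.** *Compactness.* Replace $\mathcal Y$ by $\mathcal Y_\delta$ in (5.3), and call the resulting potential $Y_\delta$. Since $|v|^2=4|x|^2\lambda^{-4}$ and $\tau_\gamma\le C\lambda^{-3}$, we have $Y_\delta\ge-C$ uniformly for small $\delta$. As $\delta\to0$, it converges pointwise to
$$Y_0=|v|^2-\tau_\gamma+\theta V_0+c_\theta-\tfrac14H_0^2\ \ge\ \lambda^{-4}-C .$$

Recall that $\beta\ge1/20$ and $\ell\le C\delta$. So (5.3) shows that $U_\delta$ is bounded in $H_0^1(B_2)$ and that $\|U_\delta-\psi_\delta\|_{L^2}\le C\delta$. Along a subsequence, $U_\delta\rightharpoonup\psi$ in $H_0^1(B_2)$, and $\psi_\delta\to\psi$ in $L^2$ and almost everywhere. The limit $\psi$ vanishes outside $B_1$.

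It follows that $\phi_\delta$ converges in $L^2$ and almost everywhere to $\phi=\theta^{-1/2}|\psi|\in H_0^1(B_1)$. In particular $\int\phi^2dV=1$. Moreover $\psi=\Phi(\phi)$, so $|\nabla\psi|=|\nabla\phi|$ almost everywhere.

Finally, $\beta\to1$ boundedly and almost everywhere. Weak lower semicontinuity and Fatou's lemma applied to (5.3) give
$$\int\big(|\nabla\phi|^2+Y_0\phi^2\big)dV\le0.$$
The lower bound on $Y_0$ shows that $\phi\in\mathcal H$. ∎

### 5.2. Proof of Theorem 2.2

Fix a point $o$ and a unit timelike vector $\mathbf n_o$ for $\mathbf g$ at $o$. Let $\mu_o=\mathbf T(\mathbf n_o,\mathbf n_o)$.

Near $o$, the hypersurface $\exp_o(\mathbf n_o^\perp)$ is spacelike and has $k(o)=0$. By (1.1), its scalar curvature at $o$ is $R_0=2\mu_o+2\Lambda$. Take normal coordinates $x$ on it, centered at $o$, and extend them to Gaussian coordinates, so that $\mathbf g=-dt^2+\gamma_t$. The metrics $\mathbf g_j$ converge uniformly in these coordinates.

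Now dilate the coordinates by a factor $1/r$ and multiply all the metrics by $r^{-2}$. This preserves (2.1), with $\Lambda$ replaced by $r^2\Lambda$. For each small fixed $r$, we are in the setting of Section 5.1. As $r\to0$, the rescaled quantities satisfy, uniformly on $\overline B_1$,
$$\gamma=I+r^2h+O(r^3),\qquad H_0=O(r^2),\qquad V_0=r^2\,\mathbf{Ric}(\mathbf n_o,\mathbf n_o)+O(r^3).$$
Here $h$ is the quadratic term of the metric in normal coordinates, so $\partial_a\partial_bh_{ab}-\partial_a\partial_a\operatorname{tr}h=R_0$.

Propositions 5.1 and 3.3 give
$$\theta\,\mathbf{Ric}(\mathbf n_o,\mathbf n_o)+\frac\Lambda2+\frac{2\theta\Lambda}{n-1}\le\frac{R_0}4.$$
Equivalently,
$$2\theta\Big(\mathbf{Ric}(\mathbf n_o,\mathbf n_o)+\frac{2\Lambda}{n-1}\Big)\le\mu_o\qquad\text{for all }\ 0<\theta\le\frac1{2\kappa}.$$
Letting $\theta\to0$ gives $\mu_o\ge0$. Taking $\theta=1/(2\kappa)$ gives the second inequality in (2.1). Since $o$ and $\mathbf n_o$ are arbitrary, the proof is complete. ∎

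## References

1. R. Bamler, A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature, *Math. Res. Lett.* 23 (2016), 325–337.
2. R. Bartnik, Regularity of variational maximal surfaces, *Acta Math.* 161 (1988), 145–181.
3. H.J. Brascamp and E.H. Lieb, On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, *J. Funct. Anal.* 22 (1976), 366–389.
4. T. Buchert et al., Is there proof that backreaction of inhomogeneities is irrelevant in cosmology?, *Class. Quantum Grav.* 32 (2015), 215021.
5. G.A. Burnett, The high-frequency limit in general relativity, *J. Math. Phys.* 30 (1989), 90–96.
6. C. Callias, Axial anomalies and index theorems on open spaces, *Comm. Math. Phys.* 62 (1978), 213–234.
7. F. Cavalletti and A. Mondino, Optimal transport in Lorentzian synthetic spaces, synthetic timelike Ricci curvature lower bounds and applications, *Camb. J. Math.* 12 (2024), 417–534.
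8. S. Cecchini and R. Zeidler, Scalar and mean curvature comparison via the Dirac operator, *Geom. Topol.* 28 (2024), 1167–1212.
9. J. Chu, M.-C. Lee, and J. Wan, Rigidity of positive mass theorem with fast metric decay, arXiv:2607.17236.
10. S.R. Green and R.M. Wald, New framework for analyzing the effects of small scale inhomogeneities in cosmology, *Phys. Rev. D* 83 (2011), 084020.
11. M. Gromov, Dirac and Plateau billiards in domains with corners, *Cent. Eur. J. Math.* 12 (2014), 1109–1156.
12. M. Gromov, Four lectures on scalar curvature, arXiv:1908.10612.
13. C. Huneau and J. Luk, Trilinear compensated compactness and Burnett's conjecture in general relativity, *Ann. Sci. Éc. Norm. Supér.* 57 (2024), 385–472.
14. C. Huneau and J. Luk, Burnett's conjecture in generalized wave coordinates, arXiv:2403.03470.
15. H.B. Lawson and M.-L. Michelsohn, *Spin Geometry*, Princeton University Press, 1989.
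16. B. Le Floch and P.G. LeFloch, Harmonic, radial, and shell stability of the weighted Einstein constraints on the sphere at infinity, arXiv:2607.28599.
17. B. Le Floch and P.G. LeFloch, Compensated compactness and corrector stress tensor for the Einstein equations in $T^2$ symmetry, *Port. Math.* 77 (2020), 409–421.
18. M. Llarull, Sharp estimates and the Dirac operator, *Math. Ann.* 310 (1998), 55–71.
19. J. Luk and I. Rodnianski, High-frequency limits and null dust shell solutions to the Einstein equations, arXiv:2009.08968.
20. L. Mazurowski and X. Yao, A positive mass theorem for continuous metrics, arXiv:2606.19123.
21. E. Witten, Supersymmetry and Morse theory, *J. Differential Geom.* 17 (1982), 661–692.

## Appendix A. Order of the parameters

Each parameter is chosen after those listed above it.

| Parameter | Role | Choice |
|---|---|---|
| $L$, then $c_*$ | barrier radius and obstacle height | depend only on $n$ |
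| $\theta$ | fraction of the potential in $J$ that is used | any value in $(0,1/(2\kappa)]$ |
| $r$ | size of the localization domain | tends to $0$ in Section 5.2 |
| $\delta$ | averaging scale and loss in the Poincaré constant | tends to $0$, with $r$ fixed, in Section 5.1 |
| $j$ | index of the approximating metric | large, depending on $r$ and $\delta$ |
| $\lambda_*$ | determines the smallest averaging scale | small, depending on $\Vert\mathbf g_j\Vert_{C^3}$ |

The derivatives of $\mathbf g_j$ enter only through the choice of $\lambda_*$ and the qualitative regularity of each slice. The estimates used in the passage to the limit are independent of both.
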